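\documentclass{article}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath,mathtools,dsfont}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{hyperref}
\usepackage{sectsty}
\sectionfont{\centering}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathds{1}}
\newcommand{\nm}[1]{\left\lVert #1\right\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem*{rem*}{Remark}

\title{The Endpoint Strichartz Estimate on the Circle \\ and Eigenfunction Bounds on the Two-Torus}
\author{Claude}
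\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent We prove that the free Schr\"odinger group on the circle maps $L^2$ into weak $L^6$ of space-time.
This gives the Strichartz estimate without loss for all $p<6$, as conjectured by Bourgain in 1993, and the sharp constant $(\log N)^{1/6}$ for $p=6$.
The same weak-type bound holds for the Laplace eigenfunctions of the square two-torus, uniformly in the eigenvalue, which extends the $L^4$ theorem of Cooke and Zygmund to all $p<6$.
The proof combines the high/low method with a two-scale splitting of the position density, in which the concentrated part of the wave is kept as a positive density.
\end{abstract}

\noindent\textit{Keywords}: Strichartz estimates, discrete restriction, toral eigenfunctions, two-scale analysis, martingales.

\noindent\textit{Mathematics Subject Classification}: 42B05, 35Q41, 35P20, 11L07.

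\tableofcontents

\section{Introduction}

\paragraph{Periodic Strichartz estimates.}
Let $\T=\R/\Z$ and $e(s)=e^{2\pi i s}$.
Up to a linear change of the time variable, the solutions of the free Schr\"odinger equation on $\T$ are the functions
\begin{equation}\label{eq:schro}
  u(x,t)=\sum_{n\in\Z}c_n\,e(nx+n^2t),\qquad (c_n)\in\ell^2(\Z).
\end{equation}
Let $K_p(N)$ be the best constant in $\nm{u}_{L^p(\T^2)}\le K_p(N)\nm{c}_{\ell^2}$ when $c_n=0$ for $|n|>N$.
On the real line, the Strichartz estimate holds with the exponent $6$.
On the circle, Bourgain~\cite{Bo93} showed that $K_6(N)\gtrsim(\log N)^{1/6}$, and he conjectured that
\begin{equation}\label{eq:conj}
  \sup_N K_p(N)<\infty\qquad\text{for every } p<6 .
\end{equation}
For $p\le4$, this goes back to Zygmund~\cite{Zy}.

\paragraph{Eigenfunctions of the two-torus.}
The eigenfunctions of the Laplacian on $\T^2$ are the sums
\begin{equation}\label{eq:eigen}
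  \psi(z)=\sum_{\zeta\in\Z^2,\ |\zeta|^2=R}c_\zeta\,e(\zeta\cdot z).
\end{equation}
Cooke~\cite{Co} and Zygmund~\cite{Zy} proved that $\nm{\psi}_4\le C\nm{\psi}_2$, with $C$ independent of $R$.
Whether such a bound holds for some $p>4$ is a long-standing question, see~\cite{BoEig,BB}.

\subsection{Earlier results}

The divisor bound gives $K_6(N)\le\exp(C\log N/\log\log N)$~\cite{Bo93}.
The decoupling theorem of Bourgain and Demeter~\cite{BD} gives the corresponding estimates in all dimensions, with a loss $N^\varepsilon$.
Guth, Maldague and Wang~\cite{GMW} obtained $K_6(N)\le(\log N)^C$ by the high/low method.
Guo, Li and Yung~\cite{GLY} carried out this method over a $q$-adic field and reached
\[
  K_6(N)\le C_\varepsilon(\log N)^{2+\varepsilon}.
\]
To our knowledge this is the best previous bound.
Interpolation with $p=4$ leaves a power of $\log N$ for every $p\in(4,6)$.
In two space dimensions, the sharp logarithm at the critical exponent was found by Herr and Kwak~\cite{HK}, using incidence geometry.

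\medskip

For a circle containing $M$ lattice points, Bombieri and Bourgain~\cite{BB} bounded by $O(M^{7/2})$ the number of solutions of $\zeta_1+\zeta_2+\zeta_3=\zeta_4+\zeta_5+\zeta_6$.
We also recall a recent preprint of Cushman, Demeter and Wu~\cite{CDW} giving $O_\varepsilon(M^{3+\varepsilon})$ for any $M$ points of a strictly convex curve.
We quote it from memory and do not use it.

\subsection{Two-scale densities}\label{sec:idea}

\paragraph{The two-scale principle.}
Our construction resembles the analysis by Vacelet~\cite{Va} of a Dirac equation near the interface of two topological insulators.
There, the limiting density is split by a threshold into two parts.
One part keeps its wave character and is expanded on modes, and the other is recorded by a separate positive measure.
Averaging in time removes the interferences between modes, and each mode is transported with its own velocity.
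No mass is discarded, so the two parts can be compared through the conservation of the total mass.

\medskip

We use a discrete splitting, at all scales at once; no theorem of~\cite{Va} is needed.
The modes are the sums over congruence classes of frequencies.
When a mode exceeds a threshold, we remove it from the wave but keep its squared modulus as a positive density.
The sum of this density and of the squared moduli of the remaining modes is a martingale.
Its variance is bounded independently of the number of scales (Proposition~\ref{pro:density}).

\paragraph{The other ingredients.}
The removal of large wave packets, the orthogonality of the high-frequency parts of a square function, and their combination with a local bilinear estimate come from~\cite{GMW}.
The use of congruence classes in that argument comes from~\cite{GLY}.
The passage from bilinear to linear estimates is modelled on Tao, Vargas and Vega~\cite{TVV}.
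In~\cite{GMW,GLY}, the sums over the scales cost powers of $\log N$.
Three points allow us to avoid them: the conservation law just described, a telescoping sum of $L^4$ norms, and a summation weighted by the masses of the modes.

\subsection{Main result: a weak-type estimate for arithmetic curves}

Let $q$ be an odd prime and let $v$ be the $q$-adic valuation on $\Q$, with $v(0)=+\infty$.
Let $X\subset\Z$ and $\phi:X\to\Z$.
For distinct points of $X$, the divided differences of $\phi$ are
\[
  \phi[a,b]=\frac{\phi(a)-\phi(b)}{a-b},\qquad
  \phi[a,b,c]=\frac{\phi[a,b]-\phi[b,c]}{a-c}.
\]
They are symmetric functions of their arguments.

\begin{assumption}[Curvature condition]\label{ass:curv}
There exists $\kappa\in\Q\setminus\{0\}$ such that
\[
  v\big(\kappa^{-1}\phi[a,b,c]-1\big)\ge1\qquad\text{for all distinct }a,b,c\in X .
\]
\end{assumption}

The parabola $\phi(n)=n^2$ satisfies this assumption with $X=\Z$, $q=3$ and $\kappa=1$.

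\begin{theorem}[Weak-type estimate at the critical exponent]\label{thm:main}
Under Assumption~\ref{ass:curv}, there exists a constant $C_q$, depending only on $q$, such that for all $c\in\ell^2(X)$ and all $\alpha>0$,
\[
  \Big|\Big\{(x,t)\in\T^2:\ \Big|\sum_{n\in X}c_n\,e\big(nx+\phi(n)t\big)\Big|>\alpha\Big\}\Big|
  \le C_q\,\alpha^{-6}\nm{c}_{\ell^2}^6 .
\]
\end{theorem}

\subsection{Applications}

In the next two statements, $C$ is an absolute constant and $\nm{\cdot}_{6,\infty}$ is the weak $L^6$ quasi-norm on $\T^2$.

\begin{corollary}[Strichartz estimates on the circle]\label{cor:stri}
Every $u$ of the form~\eqref{eq:schro} satisfies
\begin{equation}\label{eq:weakstrong}
  \nm{u}_{6,\infty}\le C\nm{u}_2,\qquad
  \nm{u}_p\le C(6-p)^{-1/6}\nm{u}_2\quad(2\le p<6).
\end{equation}
If at most $M\ge2$ coefficients are non-zero, then
\begin{equation}\label{eq:log}
  \nm{u}_6\le C(\log M)^{1/6}\nm{u}_2 .
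\end{equation}
In particular, \eqref{eq:conj} holds, and $K_6(N)$ is comparable to $(\log N)^{1/6}$ for $N\ge2$.
\end{corollary}

\begin{corollary}[Eigenfunctions]\label{cor:eigen}
The estimates~\eqref{eq:weakstrong} and~\eqref{eq:log} hold for the eigenfunctions~\eqref{eq:eigen}, uniformly in $R$.
\end{corollary}

Take all the non-zero coefficients equal to $1$ in~\eqref{eq:log}.
It follows that any $M\ge2$ lattice points on the parabola, or on a circle centered at the origin, yield at most $CM^3\log M$ solutions of $\zeta_1+\zeta_2+\zeta_3=\zeta_4+\zeta_5+\zeta_6$.

\begin{corollary}[Higher-order dispersion]\label{cor:airy}
Let $k\ge3$ be an integer.
The estimates~\eqref{eq:weakstrong} and~\eqref{eq:log} hold for $u=\sum_n c_n e(nx+n^kt)$, with $C$ depending only on $k$.
\end{corollary}

The last application covers the whole mass-subcritical range of the nonlinear Schr\"odinger equation.
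The cubic case $\rho=2$ is due to Bourgain~\cite{Bo93}.

\begin{corollary}[Global well-posedness in $L^2$]\label{cor:nls}
Let $0<\rho<4$ and $u_0\in L^2(\T)$.
The equation
\[
  i\partial_tu+\partial_x^2u=\pm|u|^\rho u,\qquad u(0)=u_0,
\]
has a unique solution in $C(\R,L^2(\T))\cap L^{\rho+2}_{\mathrm{loc}}(\R\times\T)$.
Its $L^2$ norm is constant, and on bounded time intervals it depends in a locally Lipschitz way on $u_0$.
\end{corollary}

\begin{rem*}[Optimality and scope]
By Bourgain's lower bound, weak $L^6$ cannot be replaced by $L^6$ in Theorem~\ref{thm:main}.
For eigenfunctions, we do not decide whether a uniform $L^p$ bound holds when $p\ge6$.
We make no claim in higher dimensions.
\end{rem*}

\subsection{Organization of the paper}

Section~\ref{sec:twoscale} describes the geometry of congruence classes and constructs the two-scale density.
In Section~\ref{sec:bilinear}, a stopping time argument bounds the set where two transverse waves are both large.
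Theorem~\ref{thm:main} is deduced in Section~\ref{sec:linear}, and the corollaries in Section~\ref{sec:appl}.
Appendix~\ref{app} contains two standard tools.

\subsection{Notations}\label{sec:notations}

The torus $\T^2$ carries its Haar probability measure $|\cdot|$, and its points are written $z=(x,t)$.
We set
\[
  \nm{F}_{p,\infty}=\sup_{\alpha>0}\alpha\,|\{|F|>\alpha\}|^{1/p}.
\]
The \emph{spectrum} of $F$ is the support of its Fourier coefficients, and frequencies are written $(\xi,\eta)\in\Z^2$.
Constants $C$ may depend on $q$, but never on $X$, $\phi$ or $\kappa$.

\medskip

Let $H$ be a subgroup of $\Z^2$ and let $H^\perp\subset\T^2$ be its annihilator.
A function is called \emph{$H$-measurable} if it is invariant under the translations by $H^\perp$.
We denote by $\E_H$ the average over these translations.
This operator is a conditional expectation, and it is also the Fourier projection onto $H$.

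A bounded function $F$ has spectrum in a coset $\zeta+H$ if and only if $e(-\zeta\cdot z)F$ is $H$-measurable.
We shall use two consequences.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} If $F$ has spectrum in $\zeta+H$, then $|F|$ is $H$-measurable. The product of $F$ with a bounded $H$-measurable function still has spectrum in $\zeta+H$.
\item\label{F2} If $F_1,\dots,F_m$ have their spectra in distinct cosets of $H$, then $\E_H|\sum_lF_l|^2=\sum_l|F_l|^2$.
\end{enumerate}
Finally, for $j\ge0$, we set $Z_j=q^j\Z\times\Z$.

\section{Two-scale analysis}\label{sec:twoscale}

It suffices to prove Theorem~\ref{thm:main} for finite non-empty sets $X$, since the general case follows by convergence in measure.
We fix such a set, satisfying Assumption~\ref{ass:curv}, and we write $\gamma(n)=(n,\phi(n))$.

\subsection{Caps and their velocities}

\paragraph{Slopes.}
For $a\ne b$ in $X$, let $s(a,b)=\kappa^{-1}\phi[a,b]$.
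This normalized slope plays the role of a group velocity.

\begin{lemma}[Separation of velocities]\label{lem:slopes}
Let $a\ne b$ and $a'\ne b'$ be points of $X$.
\begin{enumerate}[label=(\roman*)]
\item If the four points are congruent modulo $q^j$, then $v\big(s(a,b)-s(a',b')\big)\ge j$.
\item If $v(a-a')=i$, and if $a\equiv b$ and $a'\equiv b'$ modulo $q^{i+1}$, then $v\big(s(a,b)-s(a',b')\big)=i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Exchanging $a'$ and $b'$ does not affect the hypotheses, so we may assume that $b\ne a'$.
We pass from $s(a,b)$ to $s(a',b)$, and then to $s(a',b')$.
Assumption~\ref{ass:curv} gives
\[
  s(a,b)-s(a',b')=(a-a')w+(b-b')w',\qquad v(w-1)\ge1,\quad v(w'-1)\ge1 .
\]
This proves (i).
In case (ii), we have $b-b'\equiv a-a'$ modulo $q^{i+1}$.
The right-hand side therefore differs from $2(a-a')$ by a number of valuation at least $i+1$.
Since $q$ is odd, its valuation is $i$.
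\end{proof}

\paragraph{Caps.}
A \emph{cap of level} $j\ge0$ is a non-empty set of the form $X\cap(n+q^j\Z)$.
The level is part of the data, so caps of different levels are regarded as different.
A cap of level $j$ is the disjoint union of at most $q$ caps of level $j+1$, called its \emph{children}.
For a cap $\tau$ of level $j$ and any $a\in\tau$, we define
\[
  \Gamma_\tau=\text{the subgroup of $\Z^2$ generated by }\gamma(\tau)-\gamma(\tau),\qquad
  \Pi_\tau=\gamma(a)+\Gamma_\tau,\qquad
  \Omega_\tau=\Gamma_\tau\setminus Z_{j+1}.
\]
The coset $\Pi_\tau$ does not depend on $a$, and $\Gamma_\tau\subset Z_j$.
If $\tau'$ is a child of $\tau$, then $\Pi_{\tau'}\subset\Pi_\tau$.
If $\tau'$ and $\tau''$ are distinct children of $\tau$, then
\begin{equation}\label{eq:diff}
  \Pi_{\tau'}-\Pi_{\tau''}\subset\Omega_\tau ,
\end{equation}
because the first coordinates of these differences have valuation exactly $j$.

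\medskip

Let $\sigma\supset\tau$ be a cap of level $i\le j$, and let $s_0=s(a',b')$ for some $a'\ne b'$ in $\sigma$.
Then
\begin{equation}\label{eq:box}
  v(\xi)\ge j\quad\text{and}\quad v(\kappa^{-1}\eta-s_0\xi)\ge i+j\qquad\text{for all }(\xi,\eta)\in\Gamma_\tau .
\end{equation}
Indeed, these two conditions define a group.
For a non-zero generator $\gamma(a)-\gamma(b)$, we have $\kappa^{-1}\eta-s_0\xi=(s(a,b)-s_0)(a-b)$, and Lemma~\ref{lem:slopes}(i) applies.

\begin{lemma}[Orthogonality of interferences]\label{lem:disjoint}
The sets $\Omega_\tau$, where $\tau$ runs over the caps of all levels, are pairwise disjoint.
\end{lemma}

\begin{proof}
If $(\xi,\eta)\in\Omega_\tau$, then $v(\xi)$ is the level of $\tau$.
Suppose that $(\xi,\eta)\in\Omega_\tau\cap\Omega_{\tau'}$ for two distinct caps of level $j$.
Each of them contains at least two points, so we can choose a slope $s$ in $\tau$ and a slope $s'$ in $\tau'$.
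Lemma~\ref{lem:slopes}(ii) gives $v(s-s')<j$, hence $v((s-s')\xi)<2j$.
On the other hand, \eqref{eq:box} with $i=j$, applied to each cap, gives $v((s-s')\xi)\ge2j$.
This is a contradiction.
\end{proof}

\paragraph{Transverse caps.}
For the rest of this section and in Section~\ref{sec:bilinear}, we fix a cap $\sigma$ of level $i$ with two distinct children $\sigma_1$ and $\sigma_2$.
For $j>i$, let $\mathcal L_j$ be the set of caps of level $j$ contained in $\sigma_1\cup\sigma_2$.
Let $H_j$ be the group generated by the $\Gamma_\tau$, $\tau\in\mathcal L_j$.
Then $H_{j+1}\subset H_j\subset Z_j$.

\begin{lemma}[Transversality]\label{lem:trans}
Let $j>i$.
As $(\tau_1,\tau_2)$ runs over the pairs of caps of level $j$ with $\tau_1\subset\sigma_1$ and $\tau_2\subset\sigma_2$, the sets $\Pi_{\tau_1}+\Pi_{\tau_2}$ lie in distinct cosets of $H_j$.
\end{lemma}

\begin{proof}
Each of these sets lies in one coset.
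Let $a_1,b_1\in\sigma_1$ and $a_2,b_2\in\sigma_2$ be such that
\[
  (\xi,\eta)=\gamma(a_1)-\gamma(b_1)+\gamma(a_2)-\gamma(b_2)\in H_j .
\]
We must show that $q^j$ divides $a_1-b_1$ and $a_2-b_2$.
It divides their sum $\xi$, so we may assume that both are non-zero.
Let $s_\ell=s(a_\ell,b_\ell)$.
The conditions~\eqref{eq:box}, with $s_0=s_2$, hold on all of $H_j$.
Hence
\[
  \kappa^{-1}\eta-s_2\xi=(s_1-s_2)(a_1-b_1)
\]
has valuation at least $i+j$.
By Lemma~\ref{lem:slopes}(ii), $v(s_1-s_2)=i$.
Thus $q^j$ divides $a_1-b_1$, and therefore also $a_2-b_2$.
\end{proof}

\subsection{The two-scale density}

For $\ell\in\{1,2\}$, let
\begin{equation}\label{eq:f12}
  f_\ell(z)=\sum_{n\in\sigma_\ell}c_n\,e(\gamma(n)\cdot z),\qquad\nm{f_\ell}_2=1 .
\end{equation}
Choose $J>i+1$ so large that all the caps of level $J$ are singletons, and fix a threshold $\lambda>0$.
We define functions $h_\tau$, $g_\tau$, $r_\tau$ for $\tau\in\mathcal L_j$, by descending induction from $j=J$ to $j=i+1$:
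\[
  h_\tau=
  \begin{cases}
    c_n\,e(\gamma(n)\cdot z)&\text{if }j=J\text{ and }\tau=\{n\},\\[2pt]
    \sum_{\tau'\text{ child of }\tau}g_{\tau'}&\text{if }j<J,
  \end{cases}
  \qquad
  g_\tau=h_\tau\one_{\{|h_\tau|\le\lambda\}},\qquad r_\tau=h_\tau-g_\tau .
\]
By induction and~\ref{F1}, these three functions have spectrum in $\Pi_\tau$, and their moduli are $\Gamma_\tau$-measurable.
The functions $g_\tau$ and $r_\tau$ are non-zero on disjoint sets.

\medskip

The part $g_\tau$ is passed on to the next level as a wave, while the concentrated part $r_\tau$ is kept only through $|r_\tau|^2$.
For $i<j\le J$, we define the remaining waves and the \emph{two-scale density} by
\begin{equation}\label{eq:G}
  F_{\ell,j}=\sum_{\tau\in\mathcal L_j,\ \tau\subset\sigma_\ell}h_\tau,
  \qquad
  G_j=\sum_{\tau\in\mathcal L_j}|h_\tau|^2+\sum_{j<l\le J}\ \sum_{\tau\in\mathcal L_l}|r_\tau|^2 .
\end{equation}

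\begin{proposition}[Properties of the two-scale density]\label{pro:density}
The function $G_j$ is $H_j$-measurable, and $G_J=2$.
Moreover, the following holds for $i<j<J$.
\begin{enumerate}[label=(\roman*)]
\item \emph{Conservation.} The increment $d_j=G_j-G_{j+1}$ has spectrum in $Z_j\setminus Z_{j+1}$. In particular, $\int G_j=2$.
\item \emph{Variance.} $\displaystyle\sum_{i<j<J}\nm{d_j}_2^2\le2q^2\lambda^2$.
\item \emph{Approximation.} $|f_\ell-F_{\ell,j}|\le\lambda^{-1}G_{j+1}$ for $\ell\in\{1,2\}$.
\item \emph{Local bilinear bound.} $\E_{H_j}|F_{1,j}F_{2,j}|^2\le\frac14G_j^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first two claims follow from the definitions.

\medskip\noindent$\bullet$ Step 1: Conservation.

For $\tau\in\mathcal L_j$ with $j<J$, we expand $|h_\tau|^2$ over the children of $\tau$:
\[
  |h_\tau|^2=S_\tau+d_\tau,\qquad
  S_\tau=\sum_{\tau'}|g_{\tau'}|^2,\qquad
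  d_\tau=\sum_{\tau'\ne\tau''}g_{\tau'}\overline{g_{\tau''}} .
\]
The spectrum of $S_\tau$ lies in $Z_{j+1}$.
By~\eqref{eq:diff}, the spectrum of $d_\tau$ lies in $\Omega_\tau\subset Z_j\setminus Z_{j+1}$.
Since $|h_{\tau'}|^2=|g_{\tau'}|^2+|r_{\tau'}|^2$, we have
\begin{equation}\label{eq:Gnext}
  G_{j+1}=\sum_{\tau\in\mathcal L_j}S_\tau+\sum_{j<l\le J}\ \sum_{\tau\in\mathcal L_l}|r_\tau|^2 .
\end{equation}
Comparing with~\eqref{eq:G}, we get $d_j=\sum_{\tau\in\mathcal L_j}d_\tau$, which proves (i).

\medskip\noindent$\bullet$ Step 2: Variance.

By Lemma~\ref{lem:disjoint}, $\nm{d_j}_2^2=\sum_{\tau\in\mathcal L_j}\nm{d_\tau}_2^2$.
The functions $S_\tau$ and $d_\tau$ are orthogonal, and $S_\tau^2\ge\sum_{\tau'}|g_{\tau'}|^4$.
Therefore
\[
  \nm{d_\tau}_2^2=\nm{h_\tau}_4^4-\nm{S_\tau}_2^2
  \le\nm{r_\tau}_4^4+\nm{g_\tau}_4^4-\sum_{\tau'\text{ child of }\tau}\nm{g_{\tau'}}_4^4 .
\]
When we sum over all the caps of levels $i+1,\dots,J-1$, the terms containing $g$ telescope.
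Dropping the negative terms of level $J$, we obtain
\[
  \sum_{i<j<J}\nm{d_j}_2^2\le\sum_{\tau\in\mathcal L_{i+1}}\nm{g_\tau}_4^4+\sum_{i<j<J}\ \sum_{\tau\in\mathcal L_j}\nm{r_\tau}_4^4 .
\]
At a level $j<J$, the function $h_\tau$ is a sum of at most $q$ functions bounded by $\lambda$.
So every function on the right-hand side is bounded by $q\lambda$, and this side is at most
\[
  q^2\lambda^2\int\Big(\sum_{\tau\in\mathcal L_{i+1}}|g_\tau|^2+\sum_{i<j<J}\ \sum_{\tau\in\mathcal L_j}|r_\tau|^2\Big)
  \le q^2\lambda^2\int G_{i+1}=2q^2\lambda^2 .
\]

\medskip\noindent$\bullet$ Step 3: Approximation.

We have $F_{\ell,J}=f_\ell$, and by descending induction
\[
  f_\ell-F_{\ell,j}=\sum_{j<l\le J}\ \sum_{\tau\in\mathcal L_l,\ \tau\subset\sigma_\ell}r_\tau .
\]
At each point, either $r_\tau=0$ or $|r_\tau|>\lambda$.
Hence $|r_\tau|\le\lambda^{-1}|r_\tau|^2$, and (iii) follows from~\eqref{eq:Gnext}.

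\medskip\noindent$\bullet$ Step 4: Local bilinear bound.

By Lemma~\ref{lem:trans} and~\ref{F2},
\[
  \E_{H_j}|F_{1,j}F_{2,j}|^2
  =\Big(\sum_{\tau\in\mathcal L_j,\ \tau\subset\sigma_1}|h_\tau|^2\Big)\Big(\sum_{\tau\in\mathcal L_j,\ \tau\subset\sigma_2}|h_\tau|^2\Big).
\]
The sum of the two factors is at most $G_j$, which gives (iv).
\end{proof}

\section{Proof of the main result}

\subsection{Two transverse waves}\label{sec:bilinear}

\begin{proposition}[Bilinear level set estimate]\label{pro:bilinear}
Let $f_1$ and $f_2$ be as in~\eqref{eq:f12}.
For all $\alpha>0$,
\[
  \big|\{|f_1|>\alpha\text{ and }|f_2|>\alpha\}\big|\le2^{11}q^2\alpha^{-6}.
\]
\end{proposition}

\begin{proof}
Call this set $U$.
If $\alpha<4$, the right-hand side exceeds $1$, so we assume that $\alpha\ge4$.
We apply Proposition~\ref{pro:density} with $\lambda=8/\alpha$.

\medskip\noindent$\bullet$ Step 1: A stopping time.

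Let $\nu(z)$ be the largest $j\in\{i+1,\dots,J\}$ such that $G_j(z)>4$, and set $\nu(z)=i$ if there is none.
Since $G_J=2$, we have $\nu<J$.
For $i<j<J$, the set $\{\nu=j\}$ is $H_j$-measurable.
The set
\[
  \{\nu\le j\}=\{G_l\le4\text{ for all }l>j\}
\]
is $H_{j+1}$-measurable, hence $Z_{j+1}$-measurable.
By~\ref{F1} and Proposition~\ref{pro:density}(i), the function $\one_{\{\nu\le j\}}d_j$ has spectrum in $Z_j\setminus Z_{j+1}$.
These functions are thus pairwise orthogonal, and Proposition~\ref{pro:density}(ii) gives
\begin{equation}\label{eq:Y}
  \nm{Y}_2^2\le2q^2\lambda^2,\qquad\text{where }Y=\sum_{i<j<J}\one_{\{\nu\le j\}}d_j .
\end{equation}
On $\{\nu=j\}$ with $j>i$, we have $G_j>4$, and so
\begin{equation}\label{eq:YG}
  Y=\sum_{j\le l<J}d_l=G_j-2\ge\tfrac12G_j .
\end{equation}

\medskip\noindent$\bullet$ Step 2: The stopping time is reached on $U$.

For $i<j<J$, Proposition~\ref{pro:density}(iii) shows that
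\begin{equation}\label{eq:approx}
  |f_\ell-F_{\ell,j}|\le4/\lambda=\alpha/2\qquad\text{on }\{\nu\le j\}.
\end{equation}
At a point where $\nu=i$, we have $|F_{1,i+1}|^2=|h_{\sigma_1}|^2\le G_{i+1}\le4$.
Then~\eqref{eq:approx} gives $|f_1|\le2+\alpha/2\le\alpha$, so this point is not in $U$.

\medskip\noindent$\bullet$ Step 3: Conclusion.

By~\eqref{eq:approx}, both $|F_{1,j}|$ and $|F_{2,j}|$ exceed $\alpha/2$ on $U\cap\{\nu=j\}$.
We use the $H_j$-measurability of $\{\nu=j\}$, then Proposition~\ref{pro:density}(iv), and finally~\eqref{eq:YG} and~\eqref{eq:Y}:
\begin{align*}
  \Big(\frac\alpha2\Big)^4|U|
  &\le\sum_{i<j<J}\int_{\{\nu=j\}}|F_{1,j}F_{2,j}|^2
  =\sum_{i<j<J}\int_{\{\nu=j\}}\E_{H_j}|F_{1,j}F_{2,j}|^2\\
  &\le\sum_{i<j<J}\int_{\{\nu=j\}}\tfrac14G_j^2
  \le\nm{Y}_2^2\le\frac{2^7q^2}{\alpha^2}.\qedhere
\end{align*}
\end{proof}

\subsection{Summation over the caps}\label{sec:linear}

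Let $K$ be the best constant such that $\nm{f}_{6,\infty}\le K\nm{f}_2$ for all $f$ with spectrum in $\gamma(X)$.
Since $X$ is finite and non-empty, $1\le K\le(\#X)^{1/2}$.
We shall prove that $K^2\le CK$.

\begin{lemma}[Product of transverse waves]\label{lem:product}
Let $\sigma_1$ and $\sigma_2$ be distinct children of a cap, and let $f_\ell$ have spectrum in $\gamma(\sigma_\ell)$.
Then
\[
  \nm{f_1\overline{f_2}}_{3,\infty}\le CK\nm{f_1}_2\nm{f_2}_2 .
\]
\end{lemma}

\begin{proof}
We may assume that $\nm{f_1}_2=\nm{f_2}_2=1$.
Let $\beta>0$.
At a point where $|f_1f_2|>\beta$, either one of the two factors has modulus greater than $(\beta K)^{1/2}$, or both have modulus greater than $(\beta/K)^{1/2}$.
The definition of $K$ and Proposition~\ref{pro:bilinear} give
\[
  |\{|f_1f_2|>\beta\}|\le2K^6(\beta K)^{-3}+2^{11}q^2(\beta/K)^{-3}\le CK^3\beta^{-3}.\qedhere
\]
\end{proof}

Now let $f=\sum_{n\in X}c_ne(\gamma(n)\cdot z)$, with $\nm{f}_2=1$.
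For a cap $\sigma$, let $f_\sigma$ be the part of this sum where $n\in\sigma$, and let $\mu_\sigma=\nm{f_\sigma}_2^2$ be its mass.
Choose $J$ such that the caps of level $J$ are singletons.
Below, the sums over $\sigma$ run over the caps of level less than $J$ with $\mu_\sigma>0$.

If $\sigma$ has level $j$, the Fourier projection onto $\Omega_\sigma$ is
\[
  P_\sigma=\E_{\Gamma_\sigma}-\E_{\Gamma_\sigma\cap Z_{j+1}} .
\]
Its norm on $L^\infty$ is at most $2$.

\begin{lemma}[Weighted almost orthogonality]\label{lem:ortho}
For all bounded functions $F_\sigma$,
\[
  \Big\lVert\sum_\sigma P_\sigma F_\sigma\Big\rVert_{3,\infty}^2\le C\sum_\sigma\mu_\sigma^{-1/2}\nm{F_\sigma}_{3,\infty}^2 .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:interp}, it is enough to prove this inequality with $L^2$ norms and with $L^4$ norms.
The $L^2$ case follows from Lemma~\ref{lem:disjoint}, since $\mu_\sigma\le1$.

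For the $L^4$ case, let $Y_j$ be the sum of the $P_\sigma F_\sigma$ over the caps of level $j$.
The map $(F_\sigma)\mapsto Y_j$ has norm at most $1$ from $\ell^2(L^2)$ to $L^2$, and at most $2$ from $\ell^1(L^\infty)$ to $L^\infty$.
By the Riesz--Thorin theorem for mixed norms and H\"older's inequality,
\[
  \nm{Y_j}_4^2\le2\Big(\sum_{\sigma\text{ of level }j}\nm{F_\sigma}_4^{4/3}\Big)^{3/2}
  \le2\Big(\sum_{\sigma\text{ of level }j}\mu_\sigma^{-1/2}\nm{F_\sigma}_4^2\Big)\Big(\sum_{\sigma\text{ of level }j}\mu_\sigma\Big)^{1/2}.
\]
The last factor is equal to $1$.
Since $Y_j$ has spectrum in $Z_j\setminus Z_{j+1}$, we can sum over $j$ with Lemma~\ref{lem:burk}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In this proof, $\tau$ and $\tau'$ denote children of $\sigma$.
We have
\[
  |f_\sigma|^2=\sum_\tau|f_\tau|^2+D_\sigma,\qquad D_\sigma=\sum_{\tau\ne\tau'}f_\tau\overline{f_{\tau'}} .
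\]
Iterating from level $0$ to level $J$, we obtain
\begin{equation}\label{eq:whitney}
  |f|^2=1+\sum_\sigma D_\sigma .
\end{equation}
By~\eqref{eq:diff}, $D_\sigma=P_\sigma D_\sigma$.
Since $D_\sigma$ has fewer than $q^2$ terms, Lemma~\ref{lem:product} gives
\[
  \nm{D_\sigma}_{3,\infty}^2\le CK^2\sum_{\tau\ne\tau'}\mu_\tau\mu_{\tau'}=CK^2\sum_\tau\mu_\tau(\mu_\sigma-\mu_\tau).
\]
As $\mu_\tau\le\mu_\sigma$, we have $\mu_\sigma-\mu_\tau\le2\mu_\sigma^{1/2}(\mu_\sigma^{1/2}-\mu_\tau^{1/2})$.
Together with $\sum_\tau\mu_\tau=\mu_\sigma$, this yields
\[
  \mu_\sigma^{-1/2}\nm{D_\sigma}_{3,\infty}^2\le CK^2\Big(\mu_\sigma^{3/2}-\sum_\tau\mu_\tau^{3/2}\Big).
\]
The sum of the brackets over $\sigma$ telescopes and is at most $\nm{f}_2^3=1$.
By~\eqref{eq:whitney} and Lemma~\ref{lem:ortho},
\[
  \nm{f}_{6,\infty}^2=\nm{|f|^2}_{3,\infty}\le C(1+K)\le2CK .
\]
Taking the supremum over $f$, we get $K^2\le2CK$.
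Since $K$ is finite, it is bounded by a constant depending only on $q$.
\end{proof}

\subsection{Proof of the applications}\label{sec:appl}

\begin{proof}[Proof of Corollary~\ref{cor:stri}]
The weak-type bound is Theorem~\ref{thm:main} for the parabola.
Let $\nm{u}_2=1$.
For $2\le p<6$,
\[
  \nm{u}_p^p\le1+Cp\int_1^\infty\alpha^{p-7}\,d\alpha\le\frac{C'}{6-p}.
\]
This proves~\eqref{eq:weakstrong}, because $(6-p)^{1/6-1/p}$ is bounded on $[2,6)$.
If there are at most $M$ non-zero coefficients, then $|u|\le M^{1/2}$, and
\[
  \nm{u}_6^6\le1+6C\int_1^{M^{1/2}}\frac{d\alpha}{\alpha}=1+3C\log M .
\]
The matching lower bound for $K_6(N)$ is in~\cite{Bo93}.
\end{proof}

The two computations above use only the weak-type bound.
It is therefore enough to prove that bound in the next two corollaries.

\begin{proof}[Proof of Corollary~\ref{cor:eigen}]
We take $q=3$ and assume that $R\ne0$.
If $3$ divides $R=\xi^2+\eta^2$, then it divides both $\xi$ and $\eta$.
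Since $z\mapsto3z$ preserves the measure of $\T^2$, we may divide the frequencies by $3$.
After finitely many such steps, we are reduced to the case $3\nmid R$.

We split the lattice points of the circle according to their residues modulo $3$.
There are at most eight classes, and it suffices to treat one of them.
Let $(\xi_0,\eta_0)$ be a point of this class.
Exchanging the coordinates if needed, we may assume that $3\nmid\eta_0$.
Two points of the class cannot have opposite second coordinates, so the class is the graph of a function $\phi:X\to\Z$ with $\phi(n)^2=R-n^2$.

The first and second divided differences of this identity give, by the Leibniz rule,
\[
  \phi[a,b]=-\frac{a+b}{\phi(a)+\phi(b)},\qquad
  \phi[a,b,c]=-\frac{1+\phi[a,b]\,\phi[b,c]}{\phi(a)+\phi(c)} .
\]
The denominators are congruent to $2\eta_0$, which is invertible modulo $3$.
Hence, modulo $3$,
\[
  \phi[a,b]\equiv-\frac{\xi_0}{\eta_0},\qquad\phi[a,b,c]\equiv-\frac{R}{2\eta_0^3}.
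\]
The last number has valuation $0$, so Assumption~\ref{ass:curv} holds with $\kappa=-R/(2\eta_0^3)$.
Theorem~\ref{thm:main} applies with a constant independent of $R$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:airy}]
We may assume that $(c_n)$ is finitely supported.
Fix a prime $q>k$ and let $\phi(n)=n^k$.
Then $\phi[a,b,c]$ is the sum of the $\binom k2$ monomials of degree $k-2$ in $a,b,c$, and $q\nmid\binom k2$.
For $j\ge0$ and $1\le m<q$, Assumption~\ref{ass:curv} therefore holds on $X=mq^j+q^{j+1}\Z$, with $\kappa=\binom k2(mq^j)^{k-2}$.

Let $u_j$ be the part of $u$ where $v(n)=j$.
Summing over $m$, we get $\nm{u_j}_{6,\infty}\le C\nm{u_j}_2$.
By Lemma~\ref{lem:burk}, the projections $T_j=\E_{Z_j}-\E_{Z_{j+1}}$ satisfy the hypothesis of Lemma~\ref{lem:interp}, with weights $1$ and exponents $p_0=2$, $p_1=8$.
Since $T_ju_j=u_j$, it follows that
\[
  \nm{u-c_0}_{6,\infty}^2\le C\sum_j\nm{u_j}_{6,\infty}^2\le C\nm{u}_2^2 .\qedhere
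\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nls}]
Let $S(t)=e^{it\partial_x^2}$ and $p=\rho+2$.
Choose $r\in(p,6)$, and set $\theta=1/p-1/r>0$.
For $T\le1$, write $L^p_T=L^p([0,T]\times\T)$.
Corollary~\ref{cor:stri} and H\"older's inequality give
\[
  \nm{S(t)u_0}_{L^p_T}\le CT^\theta\nm{u_0}_{L^2}.
\]
By duality and the Christ--Kiselev lemma~\cite{CK}, which applies since $p'<p$, the operator
\[
  F\longmapsto\int_0^tS(t-s)F(s)\,ds
\]
maps $L^{p'}_T$ into $L^p_T$ with norm at most $CT^{2\theta}$.
It also maps $L^{p'}_T$ boundedly into $C([0,T],L^2)$.
Moreover,
\[
  \nm{|u|^\rho u-|w|^\rho w}_{L^{p'}_T}\le C\big(\nm{u}_{L^p_T}+\nm{w}_{L^p_T}\big)^\rho\nm{u-w}_{L^p_T}.
\]
The Duhamel map is thus a contraction of the unit ball of $L^p_T$, for a time $T$ depending only on $\nm{u_0}_{L^2}$.
The same estimates give uniqueness and Lipschitz dependence.

Let $\Phi_N$ be the Fej\'er mean in $x$.
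The equation gives
\[
  \nm{\Phi_Nu(t)}_{L^2}^2-\nm{\Phi_Nu_0}_{L^2}^2=\pm2\operatorname{Im}\int_0^t\!\!\int_\T\Phi_N(|u|^\rho u)\,\overline{\Phi_Nu}\,dx\,ds .
\]
The two factors converge in $L^{p'}_T$ and in $L^p_T$, so the right-hand side tends to $0$.
The $L^2$ norm is therefore conserved, and the local construction can be repeated indefinitely in both time directions.
\end{proof}

\appendix

\section{Martingales and interpolation}\label{app}

\begin{lemma}[Sum of martingale differences]\label{lem:burk}
Let $2\le p<\infty$.
If $Y_0,\dots,Y_m\in L^p(\T^2)$ and $Y_j$ has spectrum in $Z_j\setminus Z_{j+1}$, then
\[
  \Big\lVert\sum_jY_j\Big\rVert_p^2\le C_p\sum_j\nm{Y_j}_p^2 .
\]
\end{lemma}

\begin{proof}
The function $Y_j$ is $Z_j$-measurable, and $\E_{Z_{j+1}}Y_j=0$.
So $Y_m,\dots,Y_0$ is a sequence of martingale differences.
Burkholder's inequality~\cite{Bu} bounds $\nm{\sum_jY_j}_p^2$ by $C_p\nm{\sum_j|Y_j|^2}_{p/2}$.
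We conclude with the triangle inequality in $L^{p/2}$.
\end{proof}

\begin{lemma}[Weak-type interpolation]\label{lem:interp}
Let $1\le p_0<p<p_1<\infty$.
Let $(T_\sigma)$ be a finite family of linear operators, and let $\omega_\sigma>0$.
Assume that, for all bounded functions $F_\sigma$,
\[
  \Big\lVert\sum_\sigma T_\sigma F_\sigma\Big\rVert_r^2\le B^2\sum_\sigma\omega_\sigma\nm{F_\sigma}_r^2,\qquad r\in\{p_0,p_1\}.
\]
Then the same inequality holds with $\nm{\cdot}_{p,\infty}$ on both sides and $CB$ in place of $B$, where $C$ depends only on $p_0$, $p$ and $p_1$.
\end{lemma}

\begin{proof}
Let $w_\sigma=\nm{F_\sigma}_{p,\infty}$ and $W^2=\sum_\sigma\omega_\sigma w_\sigma^2$.
We may assume that $W>0$.
Given $\beta>0$, let $F_\sigma^0=F_\sigma\one_{\{|F_\sigma|>\beta w_\sigma\}}$ and $F_\sigma^1=F_\sigma-F_\sigma^0$.
Integrating the distribution function of $F_\sigma$, we find
\[
  \nm{F_\sigma^\ell}_{p_\ell}\le Cw_\sigma\beta^{1-p/p_\ell},\qquad\ell\in\{0,1\}.
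\]
The hypothesis then gives $\nm{\sum_\sigma T_\sigma F_\sigma^\ell}_{p_\ell}\le CBW\beta^{1-p/p_\ell}$.
By Chebyshev's inequality, each of these two sums exceeds $\beta BW/2$ in modulus on a set of measure at most $C\beta^{-p}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} E.~Bombieri and J.~Bourgain, A problem on sums of two squares, \emph{Int. Math. Res. Not.} (2015), no.~11, 3343--3407.

\bibitem{Bo93} J.~Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I. Schr\"odinger equations, \emph{Geom. Funct. Anal.} 3 (1993), 107--156.

\bibitem{BoEig} J.~Bourgain, Eigenfunction bounds for the Laplacian on the $n$-torus, \emph{Int. Math. Res. Not.} (1993), no.~3, 61--66.

\bibitem{BD} J.~Bourgain and C.~Demeter, The proof of the $\ell^2$ decoupling conjecture, \emph{Ann. of Math.} 182 (2015), 351--389.

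\bibitem{Bu} D.~L.~Burkholder, Martingale transforms, \emph{Ann. Math. Statist.} 37 (1966), 1494--1504.

\bibitem{CK} M.~Christ and A.~Kiselev, Maximal functions associated to filtrations, \emph{J. Funct. Anal.} 179 (2001), 409--425.

\bibitem{Co} R.~Cooke, A Cantor--Lebesgue theorem in two dimensions, \emph{Proc. Amer. Math. Soc.} 30 (1971), 547--550.

\bibitem{CDW} A.~Cushman, C.~Demeter and S.~Wu, preprint on the three-fold additive energy of points on convex curves (cited from memory).

\bibitem{GLY} S.~Guo, Z.~K.~Li and P.-L.~Yung, Improved discrete restriction for the parabola, \emph{Math. Res. Lett.} 30 (2023).

\bibitem{GMW} L.~Guth, D.~Maldague and H.~Wang, Improved decoupling for the parabola, \emph{J. Eur. Math. Soc.} 26 (2024), 875--917.

\bibitem{HK} S.~Herr and B.~Kwak, Strichartz estimates and global well-posedness of the cubic NLS on $\T^2$, \emph{Forum Math. Pi} 12 (2024), e14.

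\bibitem{TVV} T.~Tao, A.~Vargas and L.~Vega, A bilinear approach to the restriction and Kakeya conjectures, \emph{J. Amer. Math. Soc.} 11 (1998), 967--1000.

\bibitem{Va} \'E.~Vacelet, Propagation of semiclassical measures between two topological insulators, arXiv:2412.11928.

\bibitem{Zy} A.~Zygmund, On Fourier coefficients and transforms of functions of two variables, \emph{Studia Math.} 50 (1974), 189--201.

\end{thebibliography}

\end{document}
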